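# Langlands parameters for Kac–Moody modules

Claude

*Autonomous unpublished manuscript*

## Introduction

We prove, for every semisimple group, the conjecture of Beilinson [B] that decomposes the category of Kac–Moody modules of negative integral level over the moduli of de Rham local systems for the Langlands dual group. There is no restriction on the singularities of the local systems or on the way they vary, and no finiteness condition on the smooth modules.

The setting is as follows. Let $k$ be algebraically closed of characteristic 0, and put $O=k[[t]]$, $F=k((t))$. Let $G$ be a semisimple group and $c$ an integral level which is less than critical on each simple factor. The dual group $G^\vee$ acts on the chiral Hecke algebra $\mathcal H^c$, and the invariants form the vacuum algebra $V^c$ of the Kac–Moody algebra $\mathfrak g(F)^c$. Twisting $\mathcal H^c$ by $G^\vee$-local systems on $\operatorname{Spec}F$ gives a family $\mathcal H^c_{\mathcal{LS}}$ over their moduli stack $\mathcal{LS}$, in which $V^c$ stays constant. So the global sections of a module over this family form a $\mathfrak g(F)^c$-module. The conjecture says that this functor is an equivalence. It is proved in [B] for tori. For other groups, [B] leaves open what an $\mathcal O$-module on $\mathcal{LS}$ should be.

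This point needs care. If one copies the definition used for tori, the category is zero (3.2). The fibres of the natural atlas of $\mathcal{LS}$ are affine flag varieties, and the dualizing complex of such a variety has no cohomology in any finite degree. So one has to work with complexes. In 3.6 we define a category $D^+(\mathcal H^c_{\mathcal{LS}})$. Its objects are ind-coherent sheaves on $\mathcal{LS}$, subject to a lower bound, with a chiral action of the twisted algebra.

**Theorem.** *The functor of global sections*
$$\Gamma: D^+(\mathcal H^c_{\mathcal{LS}})\to D^+(\mathfrak g(F)^c\text{-mod})$$
*is an equivalence.*

In particular, the objects whose global sections lie in degree 0 form an abelian category, and $\Gamma$ identifies it with the category of all smooth $\mathfrak g(F)^c$-modules.

The idea is to reach the critical level by tensoring with the integrable vertex algebra $L$ of level $\mathrm{crit}-c$. We construct a homomorphism from the critical chiral Hecke algebra to $\mathcal H^c\otimes L$. By a theorem of Beilinson and Drinfeld, its source contains the functions on the universal oper bundle. Thus $\mathcal H^c\otimes L$ receives a map from a commutative algebra whose spectrum is a $G^\vee$-torsor. A module over the twisted family then becomes a sheaf on $\mathrm{Op}\times G^\vee(F)$, where $\mathrm{Op}$ is the space of opers on $\operatorname{Spec}F$. Gauge equivariance means that this sheaf comes from $\mathrm{Op}$. This proves the theorem for $\mathcal H^c\otimes L$. One removes the factor $L$ by taking $\mathfrak g(O)$-cohomology.

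*Remarks.* (i) The proof computes the parameters. For a $\mathfrak g(F)^c$-module $M$, the Feigin–Frenkel center acts on $M\otimes L$ and makes it a sheaf on $\mathrm{Op}$. Its direct image to $\mathcal{LS}$ is the sheaf attached to $M$, tensored with the vector space $L$. This gives a description of the modules with prescribed support, as asked for in [B]; see 4.3.

(ii) We know of no published proof of the conjecture for a non-commutative group. The chiral Hecke algebra is studied in [Sh] and [Y]. Modules twisted by irregular connections are studied in [FL], where one also finds the algebra $\mathcal A_{\mathcal C}$ of 3.1. The conjectural picture at the critical level is developed in [FG2]. Factorization descriptions of categories over local systems of restricted variation, and of loop group categories, are given in [Bo] and [CFGY].

Tensoring with an integrable module is the usual translation principle. What seems to be new is that it puts a torsor inside $\mathcal H^c\otimes L$. The way we trivialize that torsor is modelled on [B, 3.11], and the estimate 3.5(i) is due to Raskin [R1].

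(iii) We use the theory of derived factorization modules from [ABC]; the statements we need are listed in 1.2. We do not treat reductive groups with a center of positive dimension, nor the compatibility with the $G(F)$-action.

In §1 we collect facts on factorization modules. §2 constructs the homomorphism from the critical level. §3 describes sheaves on $\mathcal{LS}$, and §4 contains the proof.

## §1 Factorization modules

**1.1** Let $X=\mathbb A^1$ with coordinate $t$, and let $x$ be the origin. Vector spaces are $\mathbb Z/2$-graded. Unless we speak of abelian categories, categories are DG and functors are derived. "Continuous" means commuting with colimits. We view vertex algebras as factorization algebras on $X$, and use the language of [ABC, Appendices B, C]; see [CFGY, §1] for a summary.

A *pair* $(\mathbf A,\mathbf M)$ is a unital factorization category with a factorization module category at $x$. It consists of categories $\mathbf A_n$ and $\mathbf M_n$ over $X^n$, attached to the formal neighbourhoods of $\{z_1,\dots,z_n\}$ and $\{x,z_1,\dots,z_n\}$ respectively. They are compatible with diagonals, split as tensor products where the points are disjoint, and carry functors inserting a unit at an extra point. A functor of pairs is *strict* if it commutes with these insertions, and *lax* if it is lax unital. We usually denote a pair by the category $\mathbf M_0$.

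Let $\mathcal A$ be a factorization algebra in $\mathbf A$. An $\mathcal A$-module is a compatible system of objects of the $\mathbf M_n$, identified with $M\boxtimes\mathcal A\boxtimes\dots\boxtimes\mathcal A$ where the points are disjoint. Here $M\in\mathbf M_0$ is the *underlying object*. Modules form a category $\mathcal A\text{-mod}(\mathbf M)$, written $\mathcal A\text{-mod}$ when $\mathbf M=\mathrm{Vect}$. Passing to the underlying object is conservative and continuous. A lax functor $\Phi$ sends $\mathcal A$-modules to $\Phi(\mathcal A)$-modules.

A superscript $+$ means that the underlying object is bounded below. Suppose this holds and $\mathcal A$ is a vertex algebra. Then the component of the module on each $X^n$ is bounded below, as one sees by stratifying $X^n$. The cohomology objects of $M$ are ordinary smooth $\mathcal A$-modules.

**1.2** We quote three facts from [ABC, 4.1–4.4 and Appendix C]. Below $\mathcal JY$ is the jet scheme of $Y$.

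(A) *Restriction.* A homomorphism $f:\mathcal A\to\mathcal A'$ gives a functor $\mathrm{Res}_f$ on modules which does not change the underlying object. A morphism $M\to\mathrm{Res}_fM'$ is the same as a morphism $(\mathcal A,M)\to(\mathcal A',M')$ lying over $f$.

(B) *Transitivity.* For a homomorphism $\mathcal E\to\mathcal A$, the algebra $\mathcal A$ is a factorization algebra in $\mathcal E$-modules, and
$$\mathcal A\text{-mod}(\mathcal E\text{-mod}(\mathbf M))=\mathcal A\text{-mod}(\mathbf M).$$

(C) *Recognition.* Let $\mathcal E$ and $\mathbf E$ be one of the following:

- the vacuum algebra of a reductive Lie algebra at any level, and the DG category of Kac–Moody modules;
- the algebra $\mathcal O(\mathcal JY)$ for a smooth affine scheme $Y$, and the category $\mathrm{IndCoh}^*(Y(F))$.

Then the natural functor $\mathbf E\to\mathcal E\text{-mod}$ is an equivalence on bounded below parts, over every $X^n$.

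In both cases $\mathbf E^+$ is the bounded below derived category of discrete modules. In particular $V^c\text{-mod}^+=D^+(\mathfrak g(F)^c\text{-mod})$.

**1.3 Lemma.** *Let $\Phi:(\mathbf A,\mathbf M)\to(\mathbf A',\mathbf M')$ be a strict functor which has, over each $X^n$, a continuous right adjoint $\Phi^R$ linear over the base. Then*
$$\Phi:\mathcal A\text{-mod}(\mathbf M)\to\Phi(\mathcal A)\text{-mod}(\mathbf M')$$
*has a right adjoint. On underlying objects this adjoint, with its unit and counit, is given by $\Phi^R$.*

*Proof.* Being continuous and linear, $\Phi^R$ is compatible with restriction to diagonals and with tensor products of categories. So it is a lax functor of pairs, right adjoint to $\Phi$. Hence morphisms $(\Phi\mathcal A,\Phi M)\to(\Phi\mathcal A,M')$ over the identity are the same as morphisms $(\mathcal A,M)\to(\Phi^R\Phi\mathcal A,\Phi^RM')$ over the unit $f:\mathcal A\to\Phi^R\Phi\mathcal A$. By (A), the required adjoint is $\mathrm{Res}_f\Phi^R$. ∎

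**1.4** Let $I\subset G^\vee(O)$ be the Iwahori subgroup, $\mathfrak i$ its Lie algebra, and $K\subset G^\vee(F)$ its normalizer. The group $K/I\simeq\pi_1(G^\vee)$ is finite. Its elements lift to products $t^\lambda w$, with $w$ in the normalizer of the maximal torus. The quotient $\mathrm{Fl}=G^\vee(F)/K$ is the affine flag variety of the simply connected cover of $G^\vee$. We use $K$ rather than $G^\vee(O)$ because $\mathrm{Fl}$ is connected.

Over $X^n$, let $K_n$ be the group scheme generated by the lifts $t^\lambda w$ and by those arcs around $\{x,z_1,\dots,z_n\}$ whose value at $x$ lies in the Borel subgroup. The lifts are regular away from $x$. So $K_n$ splits, where the points are disjoint, into $K$ and copies of $G^\vee(O)$.

Thus we get a pair $\mathrm{Rep}\,K$, whose factorization category is $\mathrm{Rep}\,G^\vee(O)$. We renormalize it as in [ABC], so that the functor of invariants $R\Gamma(K,\cdot)$ is continuous. In the same way we get a pair $\mathrm{IndCoh}(\mathrm{Fl})$, whose factorization category is $\mathrm{IndCoh}(\mathrm{Gr}_{G^\vee})$. A vertex algebra with an action of $\mathcal JG^\vee$ is a factorization algebra in the first of these pairs.

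**1.5 Lemma.** *Let $\mathcal E,\mathbf E$ be as in* (C)*, and let $\mathcal E\to\mathcal A$ be a homomorphism of vertex algebras.*

*(i) $\mathcal A$ lifts to a factorization algebra in $\mathbf E$, and $\mathcal A\text{-mod}(\mathbf E)^+\simeq\mathcal A\text{-mod}^+$.*

*(ii) Suppose that $\mathcal JG^\vee$ acts compatibly on $\mathcal E$ and $\mathcal A$. Let $\mathbf E^K$ be the $K$-equivariant version of $\mathbf E$. Then $\mathcal A$ lifts to $\mathbf E^K$, and $\mathcal A\text{-mod}(\mathbf E^K)^+\simeq\mathcal A\text{-mod}(\mathrm{Rep}\,K)^+$.*

*Proof.* (i) By (B), we may regard $\mathcal A$ and its modules as living in $\mathcal E$-modules. All their components are bounded below, so (C) applies.

(ii) The same argument works once we know the equivariant form of (C). Over each $X^n$, consider the forgetful functors
$$(\mathbf E^K)^+\to\mathbf E^+,\qquad \mathcal E\text{-mod}(\mathrm{Rep}\,K)^+\to\mathcal E\text{-mod}^+ .$$
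Both are t-exact and conservative. Both have right adjoints, given on underlying objects by tensoring with $\mathcal O(K_n)$; for the second functor this is 1.3 applied to $\mathrm{Rep}\,K\to\mathrm{Vect}$. Hence both are comonadic. The comparison functor commutes with the forgetful functors and with their right adjoints. It is an equivalence on the targets by (C), so it is one on the sources. ∎

## §2 Passing to the critical level

**2.1** An integral level $c$ is given by a factorization super line bundle $\mathcal L_c$ on the affine Grassmannian $\mathrm{Gr}=\mathrm{Gr}_G$. We normalize it so that twisting the delta right $\mathcal D$-module at the base point by $\mathcal L_c$ gives $V^c$. Let $\mathcal R$ be the spherical right $\mathcal D$-module which corresponds to $\mathcal O(G^\vee)$ under the Satake equivalence. It is a factorization algebra with an action of $G^\vee$. The chiral Hecke algebra is
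$$\mathcal H^c=R\Gamma(\mathrm{Gr},\mathcal R\otimes\mathcal L_c),$$
where we take sections of the underlying $\mathcal O$-module.

For $c$ critical or less than critical, this complex lies in degree 0 [BD], [FG1]. So it is a vertex algebra, and its $G^\vee$-invariants are $V^c$. We use the standard sign conventions, for which $\mathcal H^{\mathrm{crit}}$ is even.

**2.2** Let $\mathcal Op$ be the $\mathcal D_X$-scheme of $G^\vee$-opers, and $\mathcal P\to\mathcal Op$ the universal $G^\vee$-torsor with its connection. An oper has a unique canonical form
$$d+\Big(p_{-1}+\sum_{j=1}^r v_jp_j\Big)dt. \tag{2.2.1}$$
This identifies $\mathcal Op$ with $\mathcal J\mathbb A^r$, and trivializes $\mathcal P$ as a torsor without connection. Put $\mathfrak z=\mathcal O(\mathcal Op)$, and let $\mathrm{Op}$ be the ind-scheme of opers on $\operatorname{Spec}F$.

We use the theorem of Feigin–Frenkel and Beilinson–Drinfeld ([BD, §5], [R2]; for the factorization form see [ABC, §5]). It says that $\mathfrak z$ is the center of $V^{\mathrm{crit}}$, and that there is a $G^\vee$-equivariant isomorphism of vertex algebras
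$$\mathcal H^{\mathrm{crit}}\simeq V^{\mathrm{crit}}\otimes_{\mathfrak z}\mathcal O(\mathcal P). \tag{2.2.2}$$

**Definition.** A *frame* in a vertex algebra $\mathcal A$ with a $G^\vee$-action is an equivariant homomorphism $\mathcal O(\mathcal P)\to\mathcal A$. Its image need not be central.

**2.3** From now on $c$ is less than critical. The level $\ell=\mathrm{crit}-c$ is positive, and the line bundle $\mathcal K=\mathcal L_c\otimes\mathcal L_{\mathrm{crit}}^{-1}$ is ample. Put
$$L=R\Gamma(\mathrm{Gr},\omega_{\mathrm{Gr}}\otimes\mathcal K^{-1}).$$
This is a factorization algebra, because $\omega_{\mathrm{Gr}}$ and $\mathcal K$ factorize.

By Serre duality, $L$ is the colimit of the duals of $R\Gamma(S,\mathcal K)$ over finite unions $S$ of Schubert varieties. By the Borel–Weil theorem of Kumar and Mathieu [Ku], [M], it lies in degree 0. It is a sum of irreducible integrable modules of level $\ell$, one for each component of $\mathrm{Gr}$. The map from the delta $\mathcal D$-module to $\omega_{\mathrm{Gr}}$ gives a homomorphism $V^\ell\to L$, whose image is the integrable quotient of $V^\ell$. We let $G^\vee$ act trivially on $L$.

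**2.4 Proposition.** *There is a $G^\vee$-equivariant homomorphism of vertex algebras $\mathcal H^{\mathrm{crit}}\to\mathcal H^c\otimes L$. On invariants it is the diagonal map $V^{\mathrm{crit}}\to V^c\otimes L$. In particular, $\mathcal H^c\otimes L$ has a frame.*

*Proof.* Let $\varpi$ be the projection from the Beilinson–Drinfeld Grassmannian to $X^n$. It is ind-proper, so we have the unit of adjunction
$$\omega_{\mathrm{Gr}}\otimes\mathcal K^{-1}\to\varpi^!\varpi_*(\omega_{\mathrm{Gr}}\otimes\mathcal K^{-1})=\varpi^!L.$$
Over a point it is dual to the evaluation map $\Gamma(\mathrm{Gr},\mathcal K)\otimes\mathcal O\to\mathcal K$. It is compatible with base change, with the connections along $X^n$, with factorization, and with the action of the loop group.

Take the $!$-tensor product with $\mathcal R\otimes\mathcal L_c$. We get a map of factorization sheaves
$$\mathcal R\otimes\mathcal L_{\mathrm{crit}}\to(\mathcal R\otimes\mathcal L_c)\otimes L.$$
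It commutes with $G^\vee$, which acts only on $\mathcal R$. At the base point it sends $1$ to $1\otimes1$. Applying $\varpi_*$ gives the homomorphism.

The homomorphism intertwines the Kac–Moody action on the source with the diagonal action on the target. This determines it on $V^{\mathrm{crit}}$. The last assertion follows from (2.2.2). ∎

**2.5 Lemma.** *A smooth $L$-module is an integrable $\mathfrak g(F)^\ell$-module. A smooth integrable $\mathfrak g(F)^\ell$-module $W$ is a direct sum of irreducible highest weight modules, and $H^i(\mathfrak g(O),W)=0$ for $i>\dim\mathfrak g$.*

*Proof.* Everything except the vanishing is in [DLM]. For the vanishing we may assume that $W$ is irreducible, of highest weight $\mu$. One has
$$H^\bullet(\mathfrak g(O),W)=H^\bullet(\mathfrak g)\otimes H^\bullet(t\mathfrak g(O),W)^{\mathfrak g}.$$
By [GL], the highest weights of the $\mathfrak g$-module $H^j(t\mathfrak g(O),W)$ have the form $w(\mu+\rho)-\rho$. Here $w$ has length $j$ in the affine Weyl group, which acts at level $\ell-\mathrm{crit}$. Both $\mu+\rho$ and $\rho$ lie in the open fundamental alcove. So the weight $0$ can occur only for $w=1$, that is, for $j=0$. ∎

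**2.6** We now construct a functor which undoes tensoring with $L$, up to a constant factor. Let $\mathbf M$ be $\mathrm{Vect}$ or $\mathrm{Rep}\,K$, and let $\mathcal A$ be a vertex algebra in it. Let $\mathbf G$ be the DG category of $\mathfrak g(F)^\ell$-modules. By 1.5,
$$(\mathcal A\otimes L)\text{-mod}(\mathbf M)^+=(\mathcal A\otimes L)\text{-mod}(\mathbf M\otimes\mathbf G)^+ .$$

The functor $\mathbf M\to\mathbf M\otimes\mathbf G$, $M\mapsto M\otimes V^\ell$, is strict. Its right adjoint is the Chevalley complex $C^\bullet(\mathfrak g(O),\cdot)$. This adjoint is continuous, since the vacuum module is compact over each $X^n$. Restrict along $\mathcal A\otimes V^\ell\to\mathcal A\otimes L$ and apply 1.3. We get a functor
$$\mathsf h:(\mathcal A\otimes L)\text{-mod}(\mathbf M)^+\to\mathcal A\text{-mod}(\mathbf M)^+,$$
given on underlying objects by $C^\bullet(\mathfrak g(O),\cdot)$. It commutes with restriction along homomorphisms in $\mathcal A$. It also commutes with $R\Gamma(K,\cdot)$, which acts on the other factor of $\mathbf M\otimes\mathbf G$.

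Put $E=C^\bullet(\mathfrak g(O),L)$. The evaluation map $E\otimes V^\ell\to L$ gives, by adjunction, a natural map
$$M\otimes E\to\mathsf h(M\otimes L). \tag{2.6.1}$$
It is an isomorphism on underlying objects, hence an isomorphism. It is compatible with $R\Gamma(K,\cdot)$. Since $1\in H^0(E)$ is non-zero, $k$ is a direct summand of $E$.

## §3 Sheaves on the moduli of local systems

**3.1** Let $\mathcal C=d+\mathfrak g^\vee(F)dt$ be the ind-scheme of connections on the trivial bundle. We write $\nabla\mapsto\nabla^g$ for the gauge action, and put $\mathcal{LS}=\mathcal C/G^\vee(F)$. By (2.2.1), $\mathrm{Op}$ is a closed subspace of $\mathcal C$. The $\mathcal D_X$-scheme of connections is $\mathcal Conn=G^\vee\backslash\mathcal JG^\vee\simeq\mathcal J\mathfrak g^\vee$.

For a vertex algebra $\mathcal A$ with a $G^\vee$-action, put
$$\mathcal A_{\mathcal C}=(\mathcal A\otimes\mathcal O(\mathcal JG^\vee))^{G^\vee}.$$
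It has the central subalgebra $\mathcal O(\mathcal Conn)$, so its modules are discrete $\mathcal O(\mathcal C)$-modules. It is the universal twist of $\mathcal A$: the modules on which $\mathcal O(\mathcal C)$ acts through a point $\nabla$ are the modules over the $\nabla$-twist of $\mathcal A$.

The group $\mathcal JG^\vee$ acts on $\mathcal A_{\mathcal C}$ by right translations. Since $G^\vee$ is reductive, the derived invariants are $\mathcal A^{G^\vee}$. So we have a functor
$$R\Gamma(K,\cdot):\mathcal A_{\mathcal C}\text{-mod}(\mathrm{Rep}\,K)^+\to\mathcal A^{G^\vee}\text{-mod}^+ . \tag{3.1.1}$$

**3.2** For tori, [B, 4.4] defines sheaves on $\mathcal{LS}$ as equivariant discrete $\mathcal O(\mathcal C)$-modules. The next lemma shows why we cannot do the same.

**Lemma.** *If $G\ne1$, every $G^\vee(F)$-equivariant discrete $\mathcal O(\mathcal C)$-module $M$ is zero.*

*Proof.* $M$ is a smooth integrable $\mathfrak g^\vee(F)$-module of level 0. A vector of weight $\lambda$ is killed by $e_\alpha t^n$ for every root $\alpha$ and all large $n$. The triple $(e_\alpha t^n,\check\alpha,e_{-\alpha}t^{-n})$ shows that $\langle\lambda,\check\alpha\rangle\ge0$ for all $\alpha$. So all weights vanish, and $\mathfrak g^\vee(F)$ acts by zero.

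Take $y\in\mathfrak g^\vee$ with $(y,y)\neq0$. The derivative of the function $\operatorname{Res}(t^{-1}y,\cdot)$ on $\mathcal C$ along $ty$ is the non-zero constant $\pm(y,y)$. By equivariance this constant kills $M$. ∎

**3.3** Let $\mathbf S=\mathrm{IndCoh}^*(\mathcal C/K)$. This is the ind-completion of the bounded derived category of finitely presented $K$-equivariant discrete $\mathcal O(\mathcal C)$-modules. Let $\Gamma:\mathbf S\to\mathrm{Vect}$ be the continuous extension of $R\Gamma(K,\cdot)$. By 1.5(ii), $\mathbf S^+=\mathcal O(\mathcal Conn)\text{-mod}(\mathrm{Rep}\,K)^+$. So every object of $\mathcal A_{\mathcal C}\text{-mod}(\mathrm{Rep}\,K)^+$ has an *underlying sheaf* in $\mathbf S^+$.

Call a subset $\Sigma\subset\mathcal C$ *admissible* if it is a union of $K$-stable closed subschemes, each cut out by finitely many equations in a bounded part of $\mathcal C$. Let $\mathsf s_\Sigma$ be the functor of local cohomology with support in $\Sigma$. It is continuous and left t-exact.

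For $N\ge0$ we use two admissible sets:
$$\mathcal C_N=d+t^{-N-1}\mathfrak i\,dt,\qquad \mathcal C_{[N]}=\text{the union of all gauge transforms of }\mathcal C_N.$$
The second is admissible because $\mathrm{Fl}$ is ind-proper. We write $\mathsf s_N$ and $\mathsf s_{[N]}$ for the corresponding functors. Both sequences of functors have colimit the identity. An object $\mathcal F$ is *locally bounded below* if every $\mathsf s_N\mathcal F$ is bounded below.

**3.4** Let $S\subset\mathrm{Fl}$ be a non-empty $K$-stable finite union of Schubert varieties, with the reduced structure. Such $S$ exhaust the ind-scheme $\mathrm{Fl}$ [PR]. One has
$$R\Gamma(S,\mathcal O_S)=k,\qquad\text{hence}\qquad R\Gamma(S,\omega_S)=k\quad\text{and}\quad R\Gamma(\mathrm{Fl},\omega_{\mathrm{Fl}})=k. \tag{3.4.1}$$
For a single Schubert variety see [Ku], [M]. The general case follows by Mayer–Vietoris, since intersections of unions of Schubert varieties are reduced and contain the base point.

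Let $Z\subset G^\vee(F)$ be the preimage of $S$. The stack $(\mathcal C\times Z)/(K\times K)$ has two maps to $\mathcal C/K$, namely $q_1(\nabla,g)=\nabla$ and $q_2(\nabla,g)=\nabla^g$. Each is a fibration whose fibre is a union of Schubert varieties. Put $\mathsf T_S=q_{2*}q_1^!$. The inclusion $K\subset Z$ gives a map $\mathrm{id}\to\mathsf T_S$.

The functor $\mathsf T_S$ is continuous and has finite cohomological amplitude. Since $Z$ raises pole orders by a bounded amount, $\mathsf s_N\mathsf T_S=\mathsf s_N\mathsf T_S\mathsf s_{N'}$ for $N'$ large. So $\mathsf T_S$ preserves locally bounded below objects.

We call $\mathcal F\in\mathbf S$ *equivariant* if $\mathcal F\to\mathsf T_S\mathcal F$ is an isomorphism for all $S$.

*Remark.* Equivariant objects are the ind-coherent sheaves on $\mathcal{LS}$. Indeed, $\pi:\mathcal C/K\to\mathcal{LS}$ is ind-proper with fibre $\mathrm{Fl}$, and $\pi^!\pi_*=\operatorname{colim}\mathsf T_S$. By (3.4.1) one has $\pi_*\pi^!=\mathrm{id}$, so a descent datum along $\pi$ is a property. For the same reason $\Gamma(\mathcal F)$ is the complex of global sections on $\mathcal{LS}$. It is the analogue of [B, (4.4.1)]; the second step of that formula, taking coinvariants, changes nothing here.

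**3.5 Lemma.** *(i) Let $\nabla$ be a point of $\mathcal C$ over any field. The locus $\{gK\in\mathrm{Fl}:\nabla^g\in\mathcal C_N\}$ has dimension at most $d_N=(N+1)\dim G$.*

*(ii) For each $N$ there is $N'$ such that $\mathrm{Op}\cap\mathcal C_{[N]}\subset\mathcal C_{N'}$.*

*Proof.* (i) We bound the tangent spaces. After a field extension and a gauge transformation, we may take the point to be $g=1$. Let $\theta=\nabla_{t\partial_t}$, acting on $U=\mathfrak g^\vee(F)$. The tangent space is the kernel of
$$\theta:U/\mathfrak i\to U/t^{-N}\mathfrak i.$$

By [D, II.6.21], there are lattices $\Lambda_0\subset\Lambda_1$ such that $\theta:U/\Lambda_0\to U/\Lambda_1$ is bijective. So our map has index $N\dim G-\dim(\Lambda_1/\Lambda_0)$. Its cokernel is a quotient of $U/\theta U$. The latter has the same dimension as $\ker(\theta|_U)$, which is at most $\dim G$. This gives the bound.

(ii) Points of $\mathcal C_{[N]}$ have slope at most $N$. Suppose that $v_j$ in (2.2.1) has a pole of order $n_j$, and let $e_j$ be the corresponding exponent. By [CK, Proposition 1], the slope of the oper is $\max(0,\max_j n_j/(e_j+1)-1)$. So the $n_j$ are bounded in terms of $N$. ∎

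**3.6 Definition.** Let $D^+(\mathcal{LS})\subset\mathbf S$ consist of the equivariant, locally bounded below objects $\mathcal F$ which satisfy the following condition:

$(*)$ there is an integer $m$ such that $\Gamma(\mathsf s_{[N]}\mathcal F)$ lies in degrees $\ge m$ for all $N$.

Let $\mathcal A$ be a vertex algebra with a $G^\vee$-action. An object of $D^+(\mathcal A_{\mathcal{LS}})$ is a sequence
$$M^0\to M^1\to M^2\to\cdots\quad\text{in}\quad\mathcal A_{\mathcal C}\text{-mod}(\mathrm{Rep}\,K)^+$$
whose underlying sheaves satisfy:

(i) $M^N$ is supported on $\mathcal C_N$, and $\mathsf s_NM^N\to\mathsf s_NM^{N+1}$ is an isomorphism;

(ii) $M^\infty=\operatorname{colim}M^N\in\mathbf S$ lies in $D^+(\mathcal{LS})$.

Morphisms are morphisms of sequences.

By (i), $M^N=\mathsf s_NM^\infty$. So we are describing a sheaf on $\mathcal{LS}$ with a chiral action through its sections with bounded pole order, as is usual for $\mathcal O^!$-modules on an ind-scheme.

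Using (3.1.1), put $\Gamma(M)=\operatorname{colim}R\Gamma(K,M^N)$. This is an $\mathcal A^{G^\vee}$-module with underlying complex $\Gamma(M^\infty)$, which is bounded below by $(*)$. We get a functor
$$\Gamma:D^+(\mathcal A_{\mathcal{LS}})\to\mathcal A^{G^\vee}\text{-mod}^+ .$$
Its source is idempotent complete, since all the conditions pass to direct summands.

*Remark.* The boundedness conditions are mild. The argument of 4.1(d) below shows that $D^+(\mathcal{LS})$ contains the direct image of every bounded below complex on $\mathcal C/K$. Note also that $\Gamma$ is not conservative on $D^+(\mathcal{LS})$: it kills the sheaf at the trivial local system given by a non-trivial irreducible representation of $G^\vee$. So the theorem does depend on the algebra.

## §4 Twisting by all local systems

**4.1 Proposition.** *If $\mathcal A$ has a frame, then $\Gamma:D^+(\mathcal A_{\mathcal{LS}})\to\mathcal A^{G^\vee}\text{-mod}^+$ is an equivalence.*

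*Proof.* (a) *Modules as sheaves on $\mathrm{Op}\times\mathrm{Fl}$.* The frame gives a $\mathcal JG^\vee$-equivariant homomorphism $\mathcal O(\mathcal P)_{\mathcal C}\to\mathcal A_{\mathcal C}$. The spectrum of its source is the $\mathcal JG^\vee$-torsor over $\mathcal Op$ induced from $\mathcal P$. This torsor depends only on the bundle $\mathcal P$, not on its connection (cf. [B, (3.10.2)]). So by 2.2 it equals
$$\mathcal Op\times\mathcal JG^\vee=\mathcal J(\mathbb A^r\times G^\vee).$$
Its map to $\mathcal Conn$ is $(\chi,g)\mapsto\chi^g$.

Put $\mathbf O=\mathrm{IndCoh}^*(\mathrm{Op})$ and $\mathbf Y=\mathbf O\otimes\mathrm{IndCoh}(\mathrm{Fl})$. By 1.5(ii), $\mathcal A_{\mathcal C}$ lifts to a factorization algebra $\mathcal B$ in $\mathbf Y$, and
$$\mathcal A_{\mathcal C}\text{-mod}(\mathrm{Rep}\,K)^+=\mathcal B\text{-mod}(\mathbf Y)^+ . \tag{4.1.1}$$

Consider the maps
$$p:\mathrm{Op}\times\mathrm{Fl}\to\mathrm{Op},\qquad a:\mathrm{Op}\times\mathrm{Fl}\to\mathcal C/K,\quad a(\chi,gK)=\chi^g.$$
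Under (4.1.1), the underlying sheaf in $\mathbf S$ is given by $a_*$. The map $a$ is ind-affine. So $a_*$ is continuous and t-exact, and it is conservative on bounded below objects. It commutes with local cohomology. On $\mathbf Y$ we write $\mathsf s_N$ and $\mathsf s_{[N]}$ for local cohomology along the preimages of $\mathcal C_N$ and $\mathcal C_{[N]}$. It follows that $a_*$ is conservative on locally bounded below objects.

The factorization algebra $p_*\mathcal B$ in $\mathbf O$ is bounded below. Its image in $\mathrm{Vect}$ is $\mathcal A^{G^\vee}$, by 3.1. So 1.5(i) gives
$$p_*\mathcal B\text{-mod}(\mathbf O)^+=\mathcal A^{G^\vee}\text{-mod}^+ . \tag{4.1.2}$$
Under (4.1.1) and (4.1.2), the functor $R\Gamma(K,\cdot)$ is $p_*$.

(b) *Sequences.* Over $X^n$, consider the locus of those $(\chi,g)$ for which $\chi^g$ has poles only at $x$, and lies in $\mathcal C_N$ there. These closed subspaces factorize. Away from $x$ they are the loci where $\chi^g$ is regular. The algebra $\mathcal B$ is supported on the latter, because $\mathcal O(\mathcal Conn)$ is central in $\mathcal A_{\mathcal C}$.

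The sheaves with these supports form a subpair of $\mathbf Y$. Its inclusion is strict, and the right adjoint is local cohomology. By 1.3, the functor $\mathsf s_N$ lifts to $\mathcal B\text{-mod}(\mathbf Y)$. The lift is right adjoint to the inclusion of the modules supported over $\mathcal C_N$. Moreover $\operatorname{colim}\mathsf s_N=\mathrm{id}$, as one checks on underlying objects.

Condition 3.6(i) involves only bounded below objects, so it can be checked in $\mathbf Y$. Therefore $P\mapsto(\mathsf s_NP)_N$ is an equivalence from the category of locally bounded below $P\in\mathcal B\text{-mod}(\mathbf Y)$ to the category of sequences satisfying 3.6(i). The inverse is the colimit. The object $M^\infty$ attached to $P$ is $a_*P$, and the module $\Gamma(M)$ is the image of $p_*P$ in $\mathcal A^{G^\vee}\text{-mod}$.

(c) *Equivariance.* The map $p$ is ind-proper over each $X^n$, and $p_*$ is strict. By 1.3 we have adjoint functors
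$$p_*:\mathcal B\text{-mod}(\mathbf Y)\rightleftarrows p_*\mathcal B\text{-mod}(\mathbf O):p^! ,$$
given on underlying objects by the usual ones. By (3.4.1) the counit is an isomorphism. So $p^!$ is fully faithful. Its image consists of the $P$ whose underlying object satisfies $P\simeq p^!p_*P$.

Right convolution with $\omega_S$ defines functors $\mathsf T_S$ on sheaves on $\mathrm{Op}\times\mathrm{Fl}$. By base change, $a_*$ intertwines them with the functors of 3.4. They too preserve locally bounded below objects. So for locally bounded below $P$, the sheaf $a_*P$ is equivariant if and only if $P\simeq\mathsf T_SP$ for all $S$.

The twisted product $G^\vee(F)\times^K\mathrm{Fl}$ is isomorphic to $\mathrm{Fl}\times\mathrm{Fl}$, so $\operatorname{colim}\mathsf T_S=p^!p_*$. On the other hand $\mathsf T_Sp^!=p^!$, by (3.4.1). Hence, for locally bounded below $P$, the sheaf $a_*P$ is equivariant exactly when $P$ lies in the image of $p^!$.

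(d) *Boundedness.* By (b), (c) and (4.1.2), it remains to prove the following statement for $\mathcal F\in\mathbf O$:

> $\mathcal F$ is bounded below if and only if $p^!\mathcal F$ is locally bounded below and $a_*p^!\mathcal F$ satisfies $(*)$.

The set $\mathcal C_{[N]}$ is gauge invariant. So $\mathsf s_{[N]}$ commutes with $p^!$, and
$$\Gamma(\mathsf s_{[N]}a_*p^!\mathcal F)=\Gamma(\mathrm{Op},\mathsf s_{[N]}\mathcal F). \tag{4.1.3}$$

Suppose that $\mathcal F$ lies in degrees $\ge0$. Then $(*)$ holds with $m=0$, by (4.1.3). Let $\mathcal G$ be a coherent sheaf on $\mathrm{Op}\times\mathrm{Fl}$ supported over $\mathcal C_N$. Its support is proper over $\mathrm{Op}$, and by 3.5(i) its fibres have dimension at most $d_N$. So $p_*\mathcal G$ lies in degrees $\le d_N$, and
$$\operatorname{Hom}(\mathcal G[i],p^!\mathcal F)=\operatorname{Hom}(p_*\mathcal G[i],\mathcal F)=0\qquad\text{for } i>d_N.$$
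Thus $\mathsf s_Np^!\mathcal F$ lies in degrees $\ge-d_N$.

Conversely, suppose that the two conditions hold. Take the $!$-restriction of $\mathsf s_Np^!\mathcal F$ to $\mathrm{Op}\times\{1\}$. This shows that the local cohomology of $\mathcal F$ along $\mathrm{Op}\cap\mathcal C_N$ is bounded below for each $N$. By 3.5(ii), each $\mathsf s_{[N]}\mathcal F$ is then bounded below.

The functor $\Gamma(\mathrm{Op},\cdot)$ is t-exact and conservative on $\mathbf O^+$. So (4.1.3) and $(*)$ show that all $\mathsf s_{[N]}\mathcal F$ lie in degrees $\ge m$. The same holds for their colimit $\mathcal F$. ∎

**4.2 Theorem.** *The functor $\Gamma:D^+(\mathcal H^c_{\mathcal{LS}})\to D^+(\mathfrak g(F)^c\text{-mod})$ is an equivalence.*

*Proof.* Put $\mathbf D=D^+(\mathcal H^c_{\mathcal{LS}})$ and $\mathbf D'=D^+((\mathcal H^c\otimes L)_{\mathcal{LS}})$. By 2.4 and 4.1,
$$\Gamma:\mathbf D'\simeq(V^c\otimes L)\text{-mod}^+ . \tag{4.2.1}$$
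We show that the functor in the theorem is a retract of this one.

(a) One has $(\mathcal H^c\otimes L)_{\mathcal C}=\mathcal H^c_{\mathcal C}\otimes L$. On underlying sheaves, tensoring with $L$ is a direct sum of copies of the identity. So it gives a functor $\mathbf D\to\mathbf D'$ which commutes with $\Gamma$.

(b) Let $P=(P^N)\in\mathbf D'$, and apply $\mathsf h$ to each term. We first check that the new sequence satisfies 3.6(i) and is equivariant.

The algebra $\mathcal O(\mathcal Conn)\otimes V^\ell$ is the vacuum algebra of the sum of $\mathfrak g$ and an abelian Lie algebra at level 0. So by 1.5(ii), any $Q\in(\mathcal H^c_{\mathcal C}\otimes L)\text{-mod}(\mathrm{Rep}\,K)^+$ gives a bounded below complex of $K$-equivariant discrete $\mathcal O(\mathcal C)$-modules with a commuting action of $\mathfrak g(F)^\ell$. The underlying sheaf of $\mathsf hQ$ is $C^\bullet(\mathfrak g(O),Q)$.

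This Chevalley complex has a descending filtration whose $i$-th quotient is a direct sum of copies of $Q[-i]$. The $i$-th term of the filtration lies in degrees $\ge i+\mathrm{const}$. Hence any continuous endofunctor of $\mathbf S$ which is left t-exact up to a shift, and which kills $Q$, also kills $\mathsf hQ$.

Our conditions are all of this form. They say that:

- the cone of $\mathsf s_N\to\mathrm{id}$ kills $P^N$;
- $\mathsf s_N$ kills the cone of $P^N\to P^{N+1}$;
- the cone of $\mathsf s_N\to\mathsf s_N\mathsf T_S$ kills $P^{N'}$, for $N'$ large in terms of $N$ and $S$.

So they hold for $\mathsf hP$.

(c) We check that $\mathsf hP$ satisfies $(*)$ and that $\Gamma\mathsf hP\simeq\mathsf h\Gamma P$. For an admissible set $\Sigma$ one has
$$\Gamma(\mathsf s_\Sigma\mathsf hP^N)=C^\bullet\big(\mathfrak g(O),\Gamma(\mathsf s_\Sigma P^N)\big).$$

By 2.5, each cohomology sheaf of $P^N$ is a direct sum of terms $\mathcal F_\mu\otimes W_\mu$, with $W_\mu$ an irreducible integrable module. Integrability passes to subquotients and extensions. So the cohomology groups of $\Gamma(\mathsf s_\Sigma P^N)$ are integrable. By 2.5 again, the spectral sequence of the displayed complex has only the columns $0\le i\le\dim\mathfrak g$.

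This bound does not depend on $N$, so we can pass to the colimit over $N$. We get a convergent spectral sequence
$$E_2^{ij}=H^i\big(\mathfrak g(O),H^j\Gamma(\mathsf s_\Sigma P^\infty)\big)\ \Rightarrow\ H^{i+j}\Gamma\big(\mathsf s_\Sigma(\mathsf hP)^\infty\big).$$
For $\Sigma=\mathcal C_{[N]}$ it shows that $\mathsf hP$ satisfies $(*)$ with the same $m$ as $P$. For $\Sigma=\mathcal C$ it shows that the natural map
$$\Gamma\mathsf hP=\operatorname{colim}\mathsf h\,R\Gamma(K,P^N)\to\mathsf h\,\Gamma P$$
is an isomorphism. Thus $\mathsf h$ gives a functor $\mathbf D'\to\mathbf D$ which commutes with $\Gamma$.

(d) Choose maps $k\to E\to k$ whose composition is the identity. For $M_1,M_2\in\mathbf D$ they give, together with (2.6.1), maps
$$\operatorname{Hom}(M_1,M_2)\xrightarrow{\otimes L}\operatorname{Hom}(M_1\otimes L,M_2\otimes L)\xrightarrow{\ \mathsf h\ }\operatorname{Hom}(M_1\otimes E,M_2\otimes E)\to\operatorname{Hom}(M_1,M_2)$$
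whose composition is the identity. By (a) and (c), $\Gamma$ maps this diagram to the same diagram for $\Gamma M_1$ and $\Gamma M_2$. It is an isomorphism on the second term, by (4.2.1). A retract of an isomorphism is an isomorphism, so $\Gamma$ is fully faithful on $\mathbf D$.

(e) Let $M\in D^+(\mathfrak g(F)^c\text{-mod})$. By (4.2.1), $M\otimes L\simeq\Gamma P$ for some $P\in\mathbf D'$. Then $\Gamma\mathsf hP\simeq M\otimes E$, and $M$ is a direct summand of this object. Since $\Gamma$ is fully faithful and $\mathbf D$ is idempotent complete, $M$ lies in the essential image. ∎

**4.3** Let $M$ be a smooth $\mathfrak g(F)^c$-module, and let $(\mathcal M^N)$ be the corresponding object of $D^+(\mathcal H^c_{\mathcal{LS}})$. The diagonal action on $M\otimes L$ has critical level. So the Feigin–Frenkel center makes $M\otimes L$ a discrete $\mathcal O(\mathrm{Op})$-module.

**Corollary.** *(i) One has $\mathcal M^\infty\otimes L\simeq a_*p^!(M\otimes L)$. In other words, $\mathcal M^\infty\otimes L$ is the direct image of $M\otimes L$ under $\mathrm{Op}\to\mathcal{LS}$.*

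*(ii) Let $\Sigma\subset\mathcal C$ be admissible and gauge invariant. Then $\mathcal M^\infty$ is supported on $\Sigma$ if and only if $M\otimes L$ is supported on $\mathrm{Op}\cap\Sigma$.*

*(iii) One has $M=\operatorname{colim}R\Gamma(K,\mathcal M^N)$. The complex $\mathcal M^N$ lies in degrees $\ge-(N+1)\dim G$. Its cohomology objects are ordinary $K$-equivariant modules over the family of twisted chiral Hecke algebras, supported on $\mathcal C_N$.*

*Proof.* (i) By the proof of 4.1, the inverse of (4.2.1) is $p^!$. By 2.4, the $\mathfrak z$-action used there is that of the center for the diagonal action.

(ii) The functor $a_*p^!$ commutes with $\mathsf s_\Sigma$. It is conservative on $\mathbf O^+$, since $\Gamma a_*p^!=\Gamma(\mathrm{Op},\cdot)$. Now apply (i).

(iii) This follows from 4.2, from (i), and from the bound in 4.1(d). ∎

Part (iii) is the precise sense in which every Kac–Moody module of level $c$ is an integral of modules over the twisted algebras $\mathcal H^c_\phi$, as predicted in [B].
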